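\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Hi}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[The weak-type constant of the Hilbert transform]
{The weak-type constant of the Hilbert transform, Riesz transforms and orthogonal martingales for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $2<p<\infty$ we determine the least constant $K_p$ in the estimate
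$$|\{|\Hi f|\ge1\}|\le K_p\|f\|_p^p,$$
where $\Hi$ is the Hilbert transform on real-valued functions on the line or the circle. This completes the results of Davis ($p=1$) and Janakiraman ($1<p\le2$). The constant is a conformal invariant of an explicit plane domain. It is attained on the line, and $K_p\sim\frac4\pi(2(p-1)/\pi)^{p-1}$ as $p\to\infty$. The same constant is optimal for orthogonal differentially subordinate martingales, and for each Riesz transform in every dimension. We also show that the constant for Hilbert-space-valued functions equals the scalar one precisely when $p\le2$.
\end{abstract}

\keywords{Hilbert transform, Riesz transform, weak-type inequality, best constant, orthogonal martingales, free boundary}
\subjclass[2020]{42A50, 60G44; Secondary: 42B20, 30C85, 35R35}

\maketitle
\tableofcontents

\section{Introduction}

How large can the set be on which the conjugate of a function exceeds a given level? To make the question precise, let
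$$\Hi^\R f(t)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(s)}{t-s}\ud s,\qquad
\Hi^\T f(t)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\pi}^\pi f(s)\cot\frac{t-s}2\ud s$$
be the Hilbert transforms on the line and on the circle. By the theorems of Kolmogorov and M.~Riesz, for each $1\le p<\infty$ there is a finite $K$ such that both operators satisfy
\begin{equation}\label{eq:weak}
|\{|\Hi f|\ge1\}|\le K\|f\|_p^p\qquad\text{for all real }f\in L^p.
\end{equation}
What is the least such $K$? The analogous question about the $L^p$-norm was answered for all $1<p<\infty$ by Pichorides \cite{Pic} and Cole; for $p\ge2$ that norm is $\cot(\pi/2p)$. As for \eqref{eq:weak}, Davis \cite{Dav} settled the case $p=1$ in 1974, and Janakiraman \cite{Jan} settled $1<p\le2$ in 2004. The best constant is
\begin{equation}\label{eq:small}
K_p=\Bigl(\frac1\pi\int_\R\frac{\bigl|\frac2\pi\log|t|\bigr|^p}{1+t^2}\ud t\Bigr)^{-1},\qquad 1\le p\le2.
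\end{equation}
To our knowledge the range $p>2$ has remained open; see \cite{Ban} for the history.

The problem has a probabilistic form. Ba\~nuelos and Wang \cite{BW} showed that Pichorides' inequality extends to orthogonal martingales under differential subordination, and \eqref{eq:small} is optimal for such martingales too \cite{BW2,Jan}. Without orthogonality, the weak-type constant for $p>2$ is $p^{p-1}/2$, as proved by Suh \cite{Suh}. With orthogonality it was unknown. Os\k{e}kowski and Yaroslavtsev \cite{OY} proved, in Banach spaces, that the best constant in $\int\Psi(\Hi^\T f)\le C\int\Phi(f)$ is also the best one for orthogonal martingales whenever $\Phi,\Psi$ are convex, and they transferred such estimates to Riesz transforms. Their special function is not explicit, and the indicator function in \eqref{eq:weak} is not convex. Convexity can be restored by passing to an equivalent norm on $L^{p,\infty}$, for which sharp bounds were found in \cite{Os}, but this changes the constant. Very recently, Ba\~nuelos, Hormozi and Volberg \cite{BHV1,BHV2} showed that \eqref{eq:small} is the weak-type constant of each Riesz transform for $1\le p\le2$.

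This paper solves the three problems, for the Hilbert transform, for orthogonal martingales and for Riesz transforms, for all $p>2$. Here is the answer. Put $q=p-1$ and
\begin{equation}\label{eq:D}
D_p=\{\sigma+i\tau:|\tau|<\ell(\sigma)\},\qquad
\ell(\sigma)=\begin{cases}
q\pi/2+\arcsin e^{\sigma},&\sigma\le0,\\
\pi/2+q\arcsin e^{-\sigma/q},&\sigma\ge0.
\end{cases}
\end{equation}
Let $\omega_p(\sigma)$ be the probability that planar Brownian motion started at $\sigma\in\R$ leaves $D_p$ at a point with negative real part. Then the best constant is
\begin{equation}\label{eq:K}
K_p=\lim_{\sigma\to+\infty}e^\sigma\omega_p(\sigma),\qquad 2<p<\infty.
\end{equation}

The change of form at $p=2$ has a simple reason. For $p\le2$ the extremal pair is a planar Brownian motion run until it leaves a horizontal strip. For $p>2$ it pays to stop unpromising paths earlier, and the curve on which to stop them is one of the unknowns. The main step of the paper is an exact solution of this free boundary problem.

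Section 2 collects standard facts. In Section 3 we construct the special function and prove the sharp estimates for martingales and for the Hilbert transform. Section 4 contains applications. The principal one, in Subsection \ref{ss:riesz}, concerns Riesz transforms. Subsection \ref{ss:size} gives elementary bounds for $K_p$ and its asymptotics, and Subsection \ref{ss:harm} treats harmonic functions. Subsection \ref{ss:hilbert} deals with complex-valued and Hilbert-space-valued functions.

\section{Preliminaries}

Until Subsection \ref{ss:hilbert}, we fix $2<p<\infty$ and $q=p-1$, and all martingales and all functions in $L^p$ are real. We write $x^{\langle q\rangle}=|x|^q\sgn x$. The torus $\T^d=(\R/2\pi\mathbb Z)^d$ carries the normalized measure.

\subsection{Hilbert and Riesz transforms}

The Riesz transform $R_j$ on $\R^d$ or $\T^d$ is the Fourier multiplier with symbol $-i\xi_j/|\xi|$, equal to $0$ at $\xi=0$. For $d=1$ it is the Hilbert transform. For a bounded operator $T$ on $L^p$, let $K(T)$ be the least constant in $|\{|Tf|\ge1\}|\le K\|f\|_p^p$. By homogeneity and Fatou's lemma, $K(T)$ can be computed on any dense subspace, and with the level set $\{|Tf|>1\}$.

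\begin{lemma}\label{lem:transfer}
We have $K(\Hi^\R)\le K(R_j^{\R^d})\le K(R_j^{\T^d})$.
\end{lemma}

\begin{proof}
Let $j=1$. Dilating the variables other than the first, we see that the multiplier $-i\xi_1/(\xi_1^2+\e^2|\xi'|^2)^{1/2}$ has the same weak-type constant as $R_1^{\R^d}$. Apply it to $f\otimes\mathbf 1_{[0,1]^{d-1}}$, where $f\in L^2(\R)\cap L^p(\R)$. As $\e\to0$, the result tends to $\Hi^\R f\otimes\mathbf 1_{[0,1]^{d-1}}$ in $L^2$. This gives the first inequality.

For the second, let $\widehat f\in C_c^\infty(\R^d\setminus\{0\})$ and put $f_L(x)=\sum_{k\in\mathbb Z^d}f(L(x+2\pi k))$. Then $R_1^{\T^d}f_L=(R_1^{\R^d}f)_L$. On $[-\pi,\pi]^d$ the terms with $k\ne0$ contribute less than any power of $1/L$ to both periodizations. Apply the inequality on $\T^d$, rescale, and let $L\to\infty$.
\end{proof}

\subsection{Orthogonal martingales}\label{ss:mart}

We follow the conventions of \cite{OY}. Martingales are c\`adl\`ag, and square brackets include the initial values. We write $N\ll M$ if $[M]-[N]$ is nonnegative and nondecreasing, and we call $M,N$ orthogonal if $[M,N]=0$. If both conditions hold, then $\Delta M\Delta N=0$ and $|\Delta N|\le|\Delta M|$, also at time $0$. Hence $N$ is continuous, $N_0=0$, and $\mathrm d[N]\le\mathrm d[M]^c$. Put $N^*=\sup_t|N_t|$ and $\|M\|_p=\sup_t\|M_t\|_p$.

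The basic example comes from a trigonometric polynomial $f$. Evaluate the harmonic extensions of $f$ and $\Hi^\T f$ along Brownian motion started at the centre of the unit disc and stopped on the circle. The resulting martingales are orthogonal, $N\ll M$, and $(M_\infty,N_\infty)$ has the distribution of $(f,\Hi^\T f)$.

The next lemma is the argument of \cite{BW,BW2}.

\begin{lemma}\label{lem:ito}
Let $U:\R^2\to\R$ be continuous, subharmonic and convex in the first variable, with $|U(x,y)|\le C(1+|x|^p)$. If $M,N$ are orthogonal martingales with $N\ll M$ and $\|M\|_p<\infty$, then $\E U(M_t,N_t)\ge\E U(M_0,0)$ for all $t$.
\end{lemma}

\begin{proof}
After mollification we may assume that $U$ is smooth. In It\^o's formula the jump terms are nonnegative by convexity. The second-order terms are
$$U_{xx}\ud[M]^c+U_{yy}\ud[N]\ge(U_{xx}+U_{yy})\ud[N]\ge0.$$
Thus $U(M,N)$ is a local submartingale. It is dominated by $C(1+(M^*)^p)$, which is integrable by Doob's inequality.
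\end{proof}

\subsection{Strips and conformal maps}

We write $\lambda=\xi+i\eta$ and
$$S=\{0<\eta<\pi/2\},\qquad S_+=S\cap\{\xi>0\},\qquad \lambda_0=i\pi/2.$$
The boundary lines of $S$ are $L_0=\R$ and $L_1=\R+\lambda_0$. A function has \emph{slow growth} if it is $O(e^{\e|\lambda|})$ for every $\e>0$. We use the Phragm\'en--Lindel\"of principle in the following form. A subharmonic function of slow growth in a strip or half-strip, which is continuous up to the boundary and nonpositive there, is nonpositive. In particular, a harmonic function of slow growth, continuous on a closed strip, is the Poisson integral of its boundary values.

We also need the local form of the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{Pom}. Suppose that a conformal map takes an open boundary segment onto a free boundary arc which is regular and of class $C^{1,\alpha}$, $0<\alpha<1$. Then its derivative extends to the segment as a locally $\alpha$-H\"older function without zeros.

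\section{Main theorem}

\begin{theorem}\label{thm:main}
Let $2<p<\infty$. The limit \eqref{eq:K} exists and is positive and finite. If $M,N$ are orthogonal martingales with $N\ll M$, then
\begin{equation}\label{eq:main}
\P(N^*\ge1)\le K_p\|M\|_p^p,
\end{equation}
and $K_p$ is the best possible constant. Moreover,
$$K(\Hi^\T)=K(\Hi^\R)=K_p,$$
and there is a nonzero $f\in L^p(\R)$ with $|\{|\Hi^\R f|\ge1\}|=K_p\|f\|_p^p$.
\end{theorem}

We first explain where the domain $D_p$ comes from. We look for a $C^1$ function $V$ of $z=x+iy$, $y>0$, with the following properties. It equals $|x|^p$ above an unknown curve, it is harmonic below that curve, and it equals $|x|^p$ minus a constant on the real axis. Write $V_x-iV_y=pW$ and consider $x>0$. Then $W=x^q$ on the curve and $\Re W=x^q$ on the axis. So the scale-invariant holomorphic function $\zeta=\log(z^q/W)$ satisfies
$$\Re e^{\zeta/q}=1\ \text{ on the curve},\qquad \Re e^{-\zeta}=1\ \text{ on the axis}.$$
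Although the region is unknown, its image under $\zeta$ is known: it is a translate of $D_p$. This is a variant of the classical hodograph method for free streamlines. The proof runs this reasoning backwards, starting from a conformal map onto $D_p$.

\begin{lemma}\label{lem:ZW}
The limit \eqref{eq:K} exists and is positive and finite. Put $\kappa=2/(\pi K_p)$. There are functions $Z,W$, holomorphic in $S$, continuous and of slow growth on $\overline S$, with the following properties.
\begin{enumerate}
\item[(i)] $Z$ is real and odd on $L_0$, $W$ is real on $L_1$, and $\Re W=(\Re Z)^{\langle q\rangle}$ on $L_0\cup L_1$.
\item[(ii)] $\Re Z>0$ in $S_+$, and $\Im W<0$ in $S\cup\{0\}$.
\item[(iii)] The function $\Theta=ZW-i\kappa(\lambda-\lambda_0)$ satisfies $\Theta'=pWZ'$.
\item[(iv)] As $r=|\lambda-\lambda_0|\to0$, we have $Z-i=O(r^{1/q})$, $W=O(r)$ and $\Theta=O(r^{p/q})$.
\item[(v)] $\Re Z$ increases along $L_0$ and $L_1$. In $S$ we have $|\arg Z'|\le\eta$ and $|\arg W'|\le\pi/2-\eta$.
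\item[(vi)] $Z$ is a homeomorphism of $\overline S$ onto the closure of $\Omega=\{x+iy:0<y<g(x)\}$, and it is conformal in $S$ and across $L_1\setminus\{\lambda_0\}$. Here $g$ is positive, even, continuous, smooth away from $0$, and $g(0)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. A conformal map.} Let $m=p\pi/2-\ell$. Thus $m(\sigma)=\arccos e^\sigma$ for $\sigma\le0$ and $m(\sigma)=q\arccos e^{-\sigma/q}$ for $\sigma\ge0$. Put
$$D_+=\{\sigma+i\tau:m(\sigma)<\tau<p\pi/2\}.$$
Let $h:S\to D_+$ be the conformal map with $h(\pm\infty)=\pm\infty$ and $h(0)=0$. The bounded harmonic function $\Im h^{-1}$ equals $0$ on the graph of $m$ and $\pi/2$ on the upper line. By the maximum principle, applied to its vertical increments, it increases in $\tau$. Hence $|\arg h'|\le\pi/2$.

The boundary of $D_+$ consists of three analytic arcs, and $h$ extends conformally across the corresponding parts of $\partial S$. There $\arg h'$ is the angle of inclination of the arc. It equals $\tau-\pi/2$ on the left half of the graph of $m$, $\pi/2-\tau/q$ on the right half, and $0$ on the upper line.

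Now put $\zeta(\lambda)=h(\log\tanh\lambda)$ and write $\zeta=\sigma+i\tau$. This maps $S_+$ conformally onto $D_+$ and sends $0,\infty,\lambda_0$ to $-\infty,0,+\infty$. The function $\arg\zeta'=\arg h'-\arg\sinh2\lambda$ is bounded. On the lower, upper and vertical sides of $S_+$, the argument of $\sinh2\lambda$ is $0$, $\pi$ and $\pi/2$. We obtain
\begin{equation}\label{eq:sides}
\begin{array}{lll}
\text{lower side:}&\arg(i\zeta')=\tau,&e^{-\zeta}=1-i\tan\tau;\\
\text{upper side:}&\arg(i\zeta')=-\tau/q,\quad&e^{\zeta/q}=1+i\tan(\tau/q);\\
\text{vertical side:}\quad&\arg(i\zeta')=0,&\tau=p\pi/2.
\end{array}
\end{equation}

\emph{Step 2. The two corners.} By reflection in the imaginary axis, $\zeta$ extends to a conformal map of $S$ onto $D_p+ip\pi/2$. It takes $L_0\setminus\{0\}$ to the part of the boundary in the left half-plane. Therefore
\begin{equation}\label{eq:omega}
\omega_p(\Re\zeta(i\eta))=1-2\eta/\pi.
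\end{equation}
Near $\lambda_0$, the function $\rho=e^{-\zeta}$ is univalent. It maps $L_1$ onto a rotated copy of the curve
$$t\mapsto t\exp\bigl(iq\sgn(t)\arcsin|t|^{1/q}\bigr),$$
which is regular and of class $C^{1,1/q}$ near $t=0$. So $\rho'$ is $1/q$-H\"older near $\lambda_0$, and $\rho'(\lambda_0)\ne0=\rho(\lambda_0)$. By \eqref{eq:omega}, the limit \eqref{eq:K} exists and equals $2/(\pi|\rho'(\lambda_0)|)$. In other words, $\kappa=|\rho'(\lambda_0)|$.

Similarly, near $0$ the function $e^{\zeta/q}$ maps $L_0$ onto a rotated copy of the $C^2$ curve $t\mapsto t\exp(iq^{-1}\sgn(t)\arcsin|t|^q)$. Hence $(e^{\zeta/q})'$ has a finite nonzero limit at $0$.

\emph{Step 3. The functions $Z$ and $W$.} On $S_+$, with the branch of the argument used in \eqref{eq:sides}, define
\begin{equation}\label{eq:ZW}
Z=\Bigl(\frac{\kappa e^\zeta}{i\zeta'}\Bigr)^{1/p},\qquad W=Z^qe^{-\zeta}.
\end{equation}
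Then $\arg Z=(\tau-\arg(i\zeta'))/p$ and $\arg W=q\arg Z-\tau$ are bounded harmonic functions. On the lower, upper and vertical sides, respectively,
\begin{equation}\label{eq:args}
(\arg Z,\arg W)=(0,-\tau),\qquad(\tau/q,0),\qquad(\pi/2,-\pi/2).
\end{equation}
Hence $0<\arg Z<\pi/2$ and $-\pi/2<\arg W<0$ in $S_+$. By the last column of \eqref{eq:sides}, $\Re W=Z^q$ on the lower side and $\Re Z=W^{1/q}$ on the upper side.

Near $\lambda_0$ we use the identities
$$Z^p=i\kappa/\rho',\qquad W=Z^q\rho,\qquad ZW=i\kappa\rho/\rho'.$$
Together with Step 2 and \eqref{eq:args}, they give $Z(\lambda_0)=i$ and (iv). Near $0$ we use $W^{p/q}=\kappa/(iq(e^{\zeta/q})')$ and $Z=W^{1/q}e^{\zeta/q}$. They show that $Z\to0$ and that $W$ has a nonzero limit, whose argument is $-\pi/2$.

Thus $Z,W$ are continuous on $\overline{S_+}$ and purely imaginary on the vertical side. Extend them to $\overline S$ by $Z(-\bar\lambda)=-\overline{Z(\lambda)}$ and $W(-\bar\lambda)=-\overline{W(\lambda)}$. We obtain (i) and (ii). Finally,
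$$qWZ'-ZW'=ZW\zeta'=-i\kappa,$$
which is equivalent to (iii).

\emph{Step 4. Growth and monotonicity.} As $\xi\to+\infty$ we have $\zeta\to0$. So the boundary values \eqref{eq:args} tend to $0$, and $\arg Z,\arg W\to0$ uniformly in $\eta$. Reflect $\log Z$ in $L_0$ and $\log W$ in $L_1$. Interior gradient estimates give $(\log Z)'\to0$ uniformly for $0\le\eta\le\pi/4$, and $(\log W)'\to0$ uniformly for $\pi/4\le\eta\le\pi/2$. Since $q\log Z-\log W=\zeta\to0$, both $Z$ and $W$ have slow growth, and
\begin{equation}\label{eq:unif}
Z(\xi+i\eta)/Z(\xi)\to1\qquad\text{uniformly in }0\le\eta\le\pi/2.
\end{equation}

The function $\arg Z$ attains its minimum on the lower side, and $\arg W$ attains its maximum on the upper side. By Hopf's lemma and the Cauchy--Riemann equations, $Z'>0$ on the lower side and $W'>0$ on the upper side. By (i) and symmetry, both $\Re Z$ and $\Re W$ are strictly increasing along $L_0$ and $L_1$.

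Apply the Phragm\'en--Lindel\"of principle to $\Re Z(\lambda)-\Re Z(\lambda+t)$, $t>0$. We get $\Re Z'\ge0$, and hence $\Re Z'>0$, in $S$. The harmonic function $\arg Z'$ is thus bounded by $\pi/2$ and vanishes on $L_0\setminus\{0\}$, so $|\arg Z'|\le\eta$. The same argument for $W$, with the two lines interchanged, completes the proof of (v).

On the lower side, $Z^p=\kappa e^\sigma/|\zeta'|$. Here $\int_1^\infty|\zeta'(\xi)|\ud\xi<\infty$, because the graph of $m$ is locally rectifiable. So the increasing function $Z(\xi)$ is unbounded. By \eqref{eq:unif}, $\Re Z\to\pm\infty$ uniformly as $\xi\to\pm\infty$. Consequently $Z$ maps $L_0$ bijectively onto $\R$, and $L_1$ bijectively onto the graph of a function $g$, which is positive by \eqref{eq:args}. The argument principle on long rectangles now gives (vi).
\end{proof}

The next lemma will allow us to join two mirror images of $\Omega$ at the point $i$ without overlap.

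\begin{lemma}\label{lem:V}
The function $V=\Re\Theta\circ Z^{-1}$ equals $|x|^p$ on the graph of $g$, and $|x|^p-K_p^{-1}$ on $\R$. Furthermore, $g\le1$.
\end{lemma}

\begin{proof}
We have $\Re\Theta=\Re(ZW)+\kappa(\eta-\pi/2)$, and $\Re(ZW)=|\Re Z|^p$ on $L_0\cup L_1$ by (i). This gives the boundary values. By (iii), $V_x-iV_y=pW\circ Z^{-1}$. So $w=|x|^p-V$ vanishes on the graph of $g$ and satisfies $w_y<0$ in $\Omega$. Hence $w>0$ in $\Omega$.

Since $q>1$, the function $(\Re Z)^q-\Re W$ is subharmonic in $S_+$. It vanishes on $\partial S_+$ and has slow growth, so it is nonpositive. That is, $w_x\le0$ in $\Omega\cap\{x>0\}$.

Now start at $x+iy\in\Omega$ with $x>0$ and move horizontally towards $iy$. As long as we stay in $\Omega$, the value of $w$ does not decrease, so we cannot reach the graph of $g$. Hence $iy\in\Omega$, which means that $y<1$.
\end{proof}

We construct the special function by a procedure which will be used again in Section 4. Call a holomorphic function $G$ on $S$ \emph{admissible} if it extends continuously to $L_1$ with real values and $|\arg G'|\le\pi/2-\eta$. By reflection, $G$ is then holomorphic across $L_1$ and nondecreasing along it.

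Define $\widetilde G$ in the upper half-plane by
$$\widetilde G(x+iy)=G\bigl(Z^{-1}(x+i\min\{y,g(x)\})\bigr).$$
This function is continuous, and it is locally Lipschitz away from $i$. It is holomorphic in $\Omega$. Above $\Omega$ it is real and depends only on $x$. So the continuous form $\Re(\widetilde G\ud z)$ is closed. Let $V_G$ be its $C^1$ primitive with $V_G(i)=0$, and put
$$U_G(x,y)=V_G\bigl(x+i(1-|y|)\bigr),\qquad x\in\R,\ |y|<1.$$

\begin{lemma}\label{lem:UG}
If $G$ is admissible, then $U_G$ is subharmonic, convex in $x$ and concave in $y$ on $\R\times(-1,1)$.
\end{lemma}

\begin{proof}
Since $g\le1$, we have $\partial_yV_G=0$ on $\R+i$. Hence $\nabla U_G$ is continuous, and it is locally Lipschitz away from the origin. By (v), $|\arg(G'/Z')|\le\pi/2$. In the two copies of $\Omega$ we therefore have
$$\partial_x^2U_G=-\partial_y^2U_G=\Re(G'/Z')\ge0.$$
Outside them, $\partial_y^2U_G=0$ and $\partial_x^2U_G\ge0$, because $G$ and $\Re Z$ both increase along $L_1$. Thus
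\begin{equation}\label{eq:hess}
\partial_x^2U_G\ge-\partial_y^2U_G\ge0
\end{equation}
in the sense of distributions away from the origin. The origin is removable, since the gradient is bounded near it.
\end{proof}

The function $pW$ is admissible. By Lemma \ref{lem:V}, $V_{pW}$ equals $V$ in $\Omega$ and $|x|^p$ above $\Omega$. Our special function is
$$U_*(x,y)=\begin{cases}U_{pW}(x,y),&|y|<1,\\|x|^p-K_p^{-1},&|y|\ge1.\end{cases}$$
It is continuous and nonincreasing in $|y|$, and
\begin{equation}\label{eq:major}
U_*(x,0)=|x|^p,\qquad |x|^p-K_p^{-1}\le U_*(x,y)\le|x|^p-K_p^{-1}\mathbf 1_{\{|y|\ge1\}}.
\end{equation}
At each point with $|y|\ge1$ it touches its convex minorant $|x|^p-K_p^{-1}$, so it has the sub-mean value property there. Hence $U_*$ is subharmonic and convex in $x$ on the whole plane.

\begin{proof}[Proof of \eqref{eq:main}]
Assume that $\|M\|_p<\infty$, fix $0<r<1$, and let $T=\inf\{t:|N_t|\ge r\}$. Apply Lemma \ref{lem:ito} to $U_*$ and the stopped martingales $M^T/r$, $N^T/r$. By \eqref{eq:major},
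$$\P(T\le t)\le K_pr^{-p}\,\E|M_{t\wedge T}|^p\le K_pr^{-p}\|M\|_p^p.$$
Let $t\to\infty$ and then $r\to1$.
\end{proof}

\begin{proof}[Proof of the remaining assertions of Theorem \ref{thm:main}]
Let $K'$ be the best constant in \eqref{eq:main}. Lemma \ref{lem:transfer} with $d=1$ and the example in Subsection \ref{ss:mart} give
$$K(\Hi^\R)\le K(\Hi^\T)\le K'\le K_p.$$
So it is enough to find an extremal function on the line.

The function $\artanh z=\frac12\log\frac{1+z}{1-z}$ maps the upper half-plane onto $S$, the interval $(-1,1)$ onto $L_0$, and $\R\setminus[-1,1]$ into $L_1$. Moreover, $\artanh z-\lambda_0=O(1/|z|)$ at infinity. Consider the functions
\begin{equation}\label{eq:hardy}
Z\circ\artanh-i,\qquad W\circ\artanh,\qquad\Theta\circ\artanh.
\end{equation}
By (iv), they are $O(|z|^{-1/q})$, $O(|z|^{-1})$ and $O(|z|^{-p/q})$ at infinity. By slow growth, they are $O(|z\mp1|^{-\e})$ near $\pm1$ for every $\e>0$. Since $p/q>1$, they belong to the Hardy spaces $H^p$, $H^{p/q}$ and $H^1$ of the half-plane, respectively.

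Put
\begin{equation}\label{eq:extremal}
f(t)=\Re Z(\artanh t),\qquad t\in\R.
\end{equation}
Then $f\in L^p$, and $\Hi^\R f=\Im Z\circ\artanh-1$ equals $-1$ on $(-1,1)$. A function in $H^1$ has integral zero over $\R$. Hence, by Lemma \ref{lem:V},
$$0=\int_\R\Re\Theta(\artanh t)\ud t=\|f\|_p^p-2K_p^{-1}.$$
Thus $|\{|\Hi^\R f|\ge1\}|\ge2=K_p\|f\|_p^p$, and the proof is complete.
\end{proof}

\section{Applications}

\subsection{Riesz transforms}\label{ss:riesz}

\begin{theorem}\label{thm:riesz}
For $2<p<\infty$, $d\ge1$ and $1\le j\le d$, we have
$$K(R_j^{\R^d})=K(R_j^{\T^d})=K_p.$$
\end{theorem}

Averaging does not preserve weak-type constants, so the method of rotations does not deduce this from Theorem \ref{thm:main}. For $1\le p\le2$, the papers \cite{BHV1,BHV2} overcome the difficulty by combining a special function with a variational argument and a compensated representation. Our proof also has ingredients of these three kinds, and we claim no novelty for that scheme. The device of replacing $f$ by $f-(-\Delta)^{1/2}u$, which leaves $R_jf$ unchanged on $\{u=0\}$, comes from \cite{OSS}. We use no results from these papers and give all the proofs. The additional input for $p>2$ is a decomposition of $U_*$, which is not harmonic in the strip, into simpler functions.

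Let $\mathcal U$ be the class of continuous functions $U:\R^2\to\R$ such that
\begin{enumerate}
\item[(a)] $U(x,y)=|x|$ for $|y|\ge1$;
\item[(b)] $U(x,y)-|x|\to0$ as $|x|\to\infty$, uniformly in $y$;
\item[(c)] $U$ is subharmonic and concave in $y$ on $\R\times(-1,1)$.
\end{enumerate}
Such a function is convex in $x$ by (c). By (b), it is then $1$-Lipschitz in $x$ and satisfies $U(x,y)\ge|x|$.

\begin{proposition}\label{prop:decomp}
There are a positive measure $\mu$ on $(0,\infty)$ and functions $U_s$, $s\in\R$, each of the form $U(x-a,y)+c$ with $U\in\mathcal U$ and $a,c\in\R$, such that
\begin{equation}\label{eq:decomp}
U_*=\int_0^\infty(U_s+U_{-s})\ud\mu(s).
\end{equation}
Moreover, $\max\{(U_s+U_{-s})(x,y),0\}\le(U_s+U_{-s})(x,0)$.
\end{proposition}

\begin{proof}
On the doubled strip $0<\eta<\pi$, put
$$G_s(\lambda)=\frac4\pi\arctan e^{\lambda-\lambda_0-s}-1,\qquad\text{so that}\quad G_s'(\lambda)=\frac2{\pi\cosh(\lambda-\lambda_0-s)}.$$
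Since $\arg\cosh(a+ib)=\arctan(\tanh a\tan b)$ for $|b|<\pi/2$, the function $G_s$ is admissible. Its real part is the bounded harmonic function with boundary values $\sgn(\xi-s)$ on both lines. Put $U_s=U_{G_s}$ for $|y|<1$.

We have $|\partial_xU_s|\le1$. As $|y|\to1$, this derivative tends to $\sgn(x-Z(s))$, while $\partial_yU_s$ stays bounded for each $x\ne Z(s)$. So $U_s(\cdot,y)$ converges locally uniformly to $|x-Z(s)|+c_s$ for some constant $c_s$. We use this limit to define $U_s$ for $|y|\ge1$. Condition (b) for the translated function follows because $\Im G_s\to0$ uniformly as $|\xi|\to\infty$. Condition (c) is Lemma \ref{lem:UG}.

Let $\mu$ be the Stieltjes measure of the increasing function $\frac p2Z(s)^q$. Then
$$pZ(\xi)^{\langle q\rangle}=\int_0^\infty\bigl(\sgn(\xi-s)+\sgn(\xi+s)\bigr)\ud\mu(s).$$
After reflection in $L_1$, the function $p\Re W$ has these boundary values on both sides of the doubled strip, and it has slow growth. Taking Poisson integrals, we find that
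$$pW=\int_0^\infty(G_s+G_{-s})\ud\mu(s).$$
Indeed, the real parts agree, both sides are real on $L_1$, and the integral converges locally uniformly because the integrand is $O(e^{-s})$. Integrating the associated forms gives \eqref{eq:decomp} for $|y|<1$. Each $U_s$ is nonincreasing in $|y|$, so monotone convergence extends \eqref{eq:decomp} to $|y|\ge1$.

Finally, $G_s+G_{-s}$ has the sign of $\xi$ on $L_1$, so $(U_s+U_{-s})(x,0)\ge0$. Together with monotonicity in $|y|$, this gives the last assertion.
\end{proof}

We now work on $\T^d$. Write $\Lambda=(-\Delta)^{1/2}$, $P_t=e^{-t\Lambda}$, $\partial=\partial_j$ and $R=-R_j=\partial\Lambda^{-1}$. Let $\bar f$ denote the mean of $f$, and let $H^s$ now denote the $L^2$-Sobolev spaces. Since $P_t$ has a symmetric probability kernel, $\int\beta(u)(u-P_tu)\ge0$ for each nondecreasing Lipschitz function $\beta$. Therefore
\begin{equation}\label{eq:kato}
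\int\beta(u)\Lambda u\ge0,\qquad u\in H^1.
\end{equation}
We first treat functions whose Riesz transform does not leave $[-1,1]$.

\begin{lemma}\label{lem:bounded}
If $U\in\mathcal U$, $f\in L^\infty(\T^d)$ and $|Rf|\le1$, then $\int U(f,Rf)\ge U(\bar f,0)$.
\end{lemma}

\begin{proof}
By bounded convergence, it suffices to consider $P_\e f$ in place of $f$. Then $a=P_tf$ and $b=P_tRf$ are smooth and harmonic on $[0,\infty)\times\T^d$, and their derivatives decay exponentially in $t$. Since $Rf$ has mean zero and the Poisson kernel is positive, $(a,b)$ stays in a compact subset of $\R\times(-1,1)$. After mollification we may assume that $U$ is smooth near this set, with $U_{xx}\ge-U_{yy}\ge0$.

Let $A=U_x(a,b)$ and $B=U_y(a,b)$, and let $\nabla$ be the gradient in all $d+1$ variables. Integration by parts gives
$$-\iint Aa_t=\iint t\,\nabla A\cdot\nabla a,\qquad I:=-\iint Bb_t=\iint t\,\nabla B\cdot\nabla b.$$
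Since $b_t=-\partial a$, integration by parts in $t$ and in the $j$-th variable gives a second expression:
$$I=\iint B\,\partial a=\iint t\,(a_t\,\partial B-B_t\,\partial a)=\iint t\,U_{yy}\,(a_t\,\partial b-b_t\,\partial a).$$
Now $\int U(f,Rf)-U(\bar f,0)=-\iint Aa_t+2I-I$. Use the second expression for $2I$ and the first one for $-I$. The terms containing $U_{xy}$ cancel, and we are left with
$$\iint t\,\Bigl(U_{xx}|\nabla a|^2-U_{yy}|\nabla b|^2+2U_{yy}(a_t\,\partial b-b_t\,\partial a)\Bigr).$$
This is nonnegative, because $2|a_t\,\partial b-b_t\,\partial a|\le|\nabla a|^2+|\nabla b|^2$.
\end{proof}

The next lemma reduces general functions to this case.

\begin{lemma}\label{lem:trunc}
Let $f\in C^\infty(\T^d)$. Let $J:[-1,1]\times\R\to\R$ be continuous and $L$-Lipschitz in the first variable. Assume that $J(\theta,y)=0$ for $|y|\ge1$ and that $J(-1,0)<\bar f<J(1,0)$. Put $\beta_n(u)=\max\{-1,\min\{nu,1\}\}$. Then for each $n\ge1$ there is $u\in H^1$ such that
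$$f-\Lambda u=J(\beta_n(u),Rf-\partial u),\qquad|Rf-\partial u|\le1.$$
\end{lemma}

\begin{proof}
Note that $J$ is bounded. Let $v=\Lambda^{-1}(f-\bar f)$, with mean zero, and let $\Lambda_\e=\Lambda+\e(1-\Delta)$. The map
$$u\mapsto v+\Lambda_\e^{-1}\bigl(\bar f-J(\beta_n(u),\partial(v-u))\bigr)$$
is continuous on $H^1$, and its range is bounded in $H^2$. By Schauder's theorem it has a fixed point $u_\e\in H^2$. Put $b_\e=Rf-\partial u_\e\in H^1$ and $J_\e=J(\beta_n(u_\e),b_\e)$. Then
\begin{equation}\label{eq:visc}
\Lambda_\e(v-u_\e)+\bar f=J_\e,\qquad\Lambda_\e b_\e=\partial J_\e.
\end{equation}

Test the second equation with $(b_\e-1)_+$. The right-hand side gives $0$, since $J_\e=0$ where $b_\e\ge1$. By \eqref{eq:kato}, the left-hand side is at least $\e\int b_\e(b_\e-1)_+$. Hence $b_\e\le1$, and similarly $b_\e\ge-1$. In particular, $\partial u_\e$ is uniformly bounded.

Next let $\Gamma(\theta,y)=\int_0^yJ(\theta,r)\ud r$, which is $L$-Lipschitz in $\theta$. Then
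$$\bigl|\partial[\Gamma(\beta_n(u_\e),b_\e)]-J_\e\,\partial b_\e\bigr|\le L\,|\partial[\beta_n(u_\e)]|\quad\text{a.e.}$$
Testing the second equation in \eqref{eq:visc} with $b_\e$ therefore gives
\begin{equation}\label{eq:half}
\|\Lambda^{1/2}b_\e\|_2^2\le-\int J_\e\,\partial b_\e\le C\,|\{|u_\e|<1/n\}|,
\end{equation}
where $C$ does not depend on $\e$.

By the first equation in \eqref{eq:visc}, $u_\e-\bar u_\e$ is bounded in $H^1$ and $\int J_\e=\bar f-\e\bar u_\e$. Suppose that $\bar u_\e\to+\infty$ along a sequence $\e\to0$. Then $u_\e\to+\infty$ in measure. Since $b_\e$ has mean zero, \eqref{eq:half} gives $b_\e\to0$ in $L^2$. So $\int J_\e\to J(1,0)>\bar f$, which is a contradiction. The limit $-\infty$ is excluded in the same way.

Thus, as $\e\to0$, the functions $u_\e$ stay bounded in $H^1$ and the functions $b_\e$ stay bounded in $H^{1/2}$. Along a subsequence, both converge in $L^2$ and almost everywhere. It remains to pass to the limit in \eqref{eq:visc}.
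\end{proof}

\begin{proposition}\label{prop:basic}
If $U\in\mathcal U$ and $f\in C^\infty(\T^d)$, then $\int U(f,Rf)\ge U(\bar f,0)$.
\end{proposition}

\begin{proof}
If $U(\bar f,0)=|\bar f|$, the claim follows from $U\ge|x|$. So assume that $U(\bar f,0)>|\bar f|$.

\emph{Step 1. The choice of $J$.} For $\delta>0$ and $|\theta|\le1$, put
$$\psi(\theta,y)=\min_{x\in\R}\bigl(U(x,y)+\delta x^2-\theta x\bigr),$$
and let $J(\theta,y)$ be the minimizer. By strong convexity, $J$ is well defined, continuous, and uniformly Lipschitz in $\theta$. By (a), it vanishes for $|y|\ge1$.

Let $e(\delta)=\sup_y\max\{\psi(1,y),\psi(-1,y)\}$. Taking $x=\pm\delta^{-1/4}$ and using (b), we see that $e(\delta)\to0$ as $\delta\to0$. Choose $\delta$ with $e(\delta)<U(\bar f,0)-|\bar f|$. Since $U(x,0)-x$ is nonincreasing, the inequality $J(1,0)\le\bar f$ would imply $\psi(1,0)\ge U(\bar f,0)-\bar f>e(\delta)$. So $J(1,0)>\bar f$, and similarly $J(-1,0)<\bar f$.

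\emph{Step 2. The estimate for fixed $n$.} Let $u_n$ be given by Lemma \ref{lem:trunc}, and put
$$f_n=f-\Lambda u_n,\qquad b_n=Rf_n=Rf-\partial u_n,\qquad\theta_n=\beta_n(u_n).$$
The function $f_n=J(\theta_n,b_n)$ is bounded and has mean $\bar f$, and $|b_n|\le1$. Lemma \ref{lem:bounded} and \eqref{eq:kato} give
\begin{equation}\label{eq:fixedn}
U(\bar f,0)\le\int\bigl(U(f_n,b_n)+\delta f_n^2+\theta_n(f-f_n)\bigr)=\int\bigl(\theta_nf+\psi(\theta_n,b_n)\bigr).
\end{equation}
The last integrand is everywhere at most $U(f,b_n)+\delta f^2$. Where $|\theta_n|=1$, it is also at most $|f|+e(\delta)$.

\emph{Step 3. Passage to the limit.} Since $J$ is bounded, the functions $u_n-\bar u_n$ are bounded in $H^1$. Along a subsequence, $u_n\to u$ almost everywhere, where either $u\equiv\pm\infty$, or $u\in H^1$ and $u_n\to u$ weakly in $H^1$. Let $E=\{u=0\}$.

At almost every point outside $E$ we have $|\theta_n|=1$ for large $n$. On $E$ we have $\partial u=0$ almost everywhere, so $b_n\to Rf$ weakly in $L^2(E)$. The functional $b\mapsto\int_EU(f,b)$ is concave and continuous on the closed convex set $\{|b|\le1\}\subset L^2(E)$, hence weakly upper semicontinuous there. By \eqref{eq:fixedn} and Fatou's lemma,
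\begin{align*}
U(\bar f,0)&\le\int_E\bigl(U(f,Rf)+\delta f^2\bigr)+\int_{\T^d\setminus E}\bigl(|f|+e(\delta)\bigr)\\
&\le\int U(f,Rf)+\delta\|f\|_2^2+e(\delta).
\end{align*}
Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riesz}]
Let $f\in C^\infty(\T^d)$. Since $R$ annihilates constants, Proposition \ref{prop:basic} holds for each $U_s$. Integrate with respect to $\mu$. The order of integration may be changed, because the last assertion of Proposition \ref{prop:decomp} shows that the positive part of the integrand is integrable. By \eqref{eq:decomp} and \eqref{eq:major},
$$0\le U_*(\bar f,0)\le\int U_*(f,Rf)\le\|f\|_p^p-K_p^{-1}|\{|Rf|\ge1\}|.$$
Hence $K(R_j^{\T^d})\le K_p$. Lemma \ref{lem:transfer} and Theorem \ref{thm:main} give the remaining inequalities.
\end{proof}

\subsection{The size of the constant}\label{ss:size}

We do not know an elementary expression for $K_p$, but \eqref{eq:K} is easy to estimate.

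\begin{theorem}
For $p>2$ and $q=p-1$,
$$\frac4\pi\cot^q\frac\pi{2q}\le K_p\le\frac4\pi\Bigl(2+\cot^2\frac\pi{2q}\Bigr)^{q/2}.$$
Consequently, as $p\to\infty$,
$$K_p=\frac4\pi\Bigl(\frac{2(p-1)}\pi\Bigr)^{p-1}\bigl(1+O(p^{-1})\bigr)\sim\frac2{ep}\cot^p\frac\pi{2p}.$$
\end{theorem}

\begin{proof}
Put $\alpha=\pi/(2q)$ and consider the univalent map $z=e^{\zeta/q}+1/\sin\alpha$ on $D_p$. It takes the part of $\partial D_p$ in the right half-plane to the rays $\arg z=\pm\alpha$, $|z|>\cot\alpha$. It takes the rest of the boundary to a crosscut of the sector $|\arg z|<\alpha$. The image of $D_p$ is the unbounded part of the sector cut off by this curve.

The points of the crosscut have the form $1/\sin\alpha\pm ire^{\pm i\varphi}$ with $0\le r\le1$ and $0\le\varphi\le\alpha$. For such points,
$$|z|^2=r^2-2r\frac{\sin\varphi}{\sin\alpha}+\frac1{\sin^2\alpha}\in[\cot^2\alpha,\,2+\cot^2\alpha].$$
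In the domain $\{|\arg z|<\alpha,\ |z|>a\}$, the circular arc has harmonic measure $\frac4\pi\arctan((a/z)^q)$ at a real point $z$. By the maximum principle, for large $\sigma$ the number $\omega_p(\sigma)$ lies between the values of this expression for $a^2=\cot^2\alpha$ and $a^2=2+\cot^2\alpha$. Since $z^q\sim e^\sigma$, the bounds follow. The asymptotics follow from $\cot\alpha=\alpha^{-1}(1+O(\alpha^2))$.
\end{proof}

\subsection{Orthogonal harmonic functions}\label{ss:harm}

The following statement is the case $p>2$ of the problem studied in \cite{Jan}, with the normalization $v(0)=0$.

\begin{corollary}
Let $\mathcal O\subset\R^d$ be a bounded domain containing $0$, and let $\nu$ be its harmonic measure at $0$. Let $u,v$ be continuous on $\overline{\mathcal O}$ and harmonic in $\mathcal O$, with $\nabla u\cdot\nabla v=0$, $|\nabla v|\le|\nabla u|$ and $v(0)=0$. Then
$$\nu(|v|\ge1)\le K_p\int_{\partial\mathcal O}|u|^p\ud\nu.$$
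The constant is already optimal for the unit disc.
\end{corollary}

\begin{proof}
Compose $u$ and $v$ with Brownian motion stopped on $\partial\mathcal O$, and apply \eqref{eq:main}. Sharpness is the equality $K(\Hi^\T)=K_p$.
\end{proof}

\subsection{Functions with values in a Hilbert space}\label{ss:hilbert}

The $L^p$-norm of the Hilbert transform does not change when real functions are replaced by Hilbert-space-valued ones. For the weak-type constant, the answer depends on $p$. Let $K_{p,X}$ be the least constant in $|\{\|\Hi^\T f\|\ge1\}|\le K\|f\|_p^p$ for $f\in L^p(\T;X)$.

\begin{theorem}
Let $X$ be a real Hilbert space of dimension at least $2$. Then $K_{p,X}=K_p$ for $1\le p\le2$, and $K_{p,X}>K_p$ for $2<p<\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1. The case $1\le p\le2$.} We use the function of \cite{Dav,Jan},
$$F(a+ib)=\E|a+B^1_T|^p,$$
where $(B^1,B^2)$ is planar Brownian motion started at $0$ and $T=\inf\{t:|b+B^2_t|\ge1\}$. It is continuous, even in $a$ and in $b$, convex in $a$, and harmonic for $|b|<1$. It dominates $|a|^p$, with equality for $|b|\ge1$. Hence $F$ is subharmonic, and it is concave in $b$ on $[-1,1]$. Also $F(0)=1/K_p$. We have
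\begin{equation}\label{eq:F}
F(a+ib)\le|a|^p+F(0),\qquad F(a+ib)\le\bigl(a^2+(1-b^2)_+\bigr)^{p/2}.
\end{equation}
The first bound follows from $|a+t|^p+|a-t|^p\le2|a|^p+2|t|^p$ and $F(ib)\le F(0)$. The second follows from Jensen's inequality and $\E T=(1-b^2)_+$.

For $x,y\in X$, define $a+ib$, up to sign, by
$$(a+ib)^2=Q(x+iy):=\|x\|^2-\|y\|^2+2i\langle x,y\rangle.$$
Then $\|x\|^2-a^2=\|y\|^2-b^2$, and this number is nonnegative because $|ab|\le\|x\|\|y\|$. In particular, $\|y\|\ge1$ implies $\|x\|^2\ge a^2+(1-b^2)_+$. By \eqref{eq:F},
$$F\bigl(\sqrt{Q(x+iy)}\bigr)\le\|x\|^p+F(0)\mathbf 1_{\{\|y\|<1\}}.$$
Since $F$ is even, $F(\sqrt z)$ is a well-defined continuous subharmonic function. If $f$ is an $X$-valued trigonometric polynomial with mean $\bar f$, then $Q(f+i\Hi^\T f)$ is an analytic polynomial with value $\|\bar f\|^2$ at the origin. Thus
$$F(0)\le F(\|\bar f\|)\le\|f\|_p^p+F(0)\,|\{\|\Hi^\T f\|<1\}|.$$
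By density, $K_{p,X}\le K_p$. The reverse inequality is clear.

\emph{Step 2. The case $p>2$.} The proof of Lemma \ref{lem:transfer} applies to $\R^2$-valued functions, so we may work on the line with $\Hi=\Hi^\R$. Let $f$ be the extremal function \eqref{eq:extremal}. For $\varphi\in C_c^\infty(-1,1)$ and small $\e$, put
$$f_\e=\Bigl(f-\Hi\bigl(1-\sqrt{1-\e^2\varphi^2}\bigr),\ -\e\Hi\varphi\Bigr).$$
On $(-1,1)$ we have $\Hi f_\e=(-\sqrt{1-\e^2\varphi^2},\e\varphi)$, which is a unit vector. Furthermore,
$$\|f_\e(\cdot)\|^2=f^2+\e^2\bigl((\Hi\varphi)^2-f\Hi(\varphi^2)\bigr)+O(\e^4)\quad\text{in }L^{p/2}.$$
Since $p/2>1$ and $\Hi$ is antisymmetric,
$$\|f_\e\|_p^p=\|f\|_p^p+\frac{p\e^2}2\int_\R\Bigl(|f|^{p-2}(\Hi\varphi)^2+\varphi^2\,\Hi(f^{\langle q\rangle})\Bigr)+o(\e^2).$$

By \eqref{eq:hardy} and Lemma \ref{lem:ZW}(i), $\Hi(f^{\langle q\rangle})=\Im W\circ\artanh$. Take $\varphi(t)=\delta^{-1/2}\varphi_0(t/\delta)$, where $\varphi_0\in C_c^\infty(-1,1)$ and $\|\varphi_0\|_2=1$. Then $(\Hi\varphi)^2\le C\delta/(\delta^2+t^2)$. The function $f\in L^p$ is continuous at $0$ and vanishes there. So, as $\delta\to0$, the last integral tends to $\Im W(0)<0$. For suitable $\delta$ and $\e$ we obtain $\|f_\e\|_p^p<2/K_p$, while $|\{\|\Hi f_\e\|\ge1\}|\ge2$.
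\end{proof}

In particular, Davis's constant is also the weak-type $(1,1)$ constant for complex-valued functions. We have not determined $K_{p,X}$ for $p>2$.

\end{document}
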